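\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\Cx{\mathbb{C}^\times}
\def\Z{\mathbb{Z}}
\def\TT{\mathbb{T}}
\def\A{\mathcal{A}}
\def\U{\mathcal{U}}
\def\R{\mathring{R}}
\def\bK{\mathbf{K}}
\def\Bt{\widetilde{B}}
\def\id{\mathrm{id}}
\def\SL{\mathrm{SL}}
\def\sx{\mathsf{x}}
\def\sy{\mathsf{y}}
\def\yh{\hat{y}}

\title{Braid variety cluster structures for arbitrary Kac--Moody groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the coordinate ring of every braid variety, and in particular of every open Richardson variety, of a complex Kac--Moody group is a locally acyclic cluster algebra. The Cartan matrix need not be symmetrizable. Along the way we prove that the exchange matrix of any braid word is totally sign-skew-symmetric.
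\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be the complex Kac--Moody group of a generalized Cartan matrix $A$. A Weyl group element $u$ and a braid word $\beta$ determine a \emph{braid variety} $\R_{u,\beta}$, which is nonempty exactly when $u$ is the product of a subword of $\beta$. We then write $u\leq\beta$. Reduced words $\beta$ give the open Richardson varieties in the flag variety of $G$. Our main result places no restriction on $A$.

\begin{theorem}\label{thm:main}
For every generalized Cartan matrix and all $u\leq\beta$, the ring $\C[\R_{u,\beta}]$ is a cluster algebra. This cluster algebra equals its upper cluster algebra, and it is sink-recurrent, locally acyclic, and really full rank. All Deodhar tori of $\R_{u,\beta}$ are cluster tori.
\end{theorem}

For $G=\SL_n$ this is the main theorem of Galashin, Lam, Sherman-Bennett, and Speyer~\cite{GLSBS}. The other finite types are treated in~\cite{CGGLSS,GLSB}. Both of these works use the longest element of the Weyl group. For symmetrizable $A$, the case $u=\id$ is also well understood~\cite{GLS,GY,SW,Qin}. For general $u$, Bao and Ye~\cite{BY} proved that $\C[\R_{u,\beta}]$ is an \emph{upper} cluster algebra when $A$ is symmetrizable; see~\cite{Bi} for a categorical study of their seeds. As noted in~\cite{BGL}, Richardson varieties were known in general to be cluster varieties only for finite Weyl groups.

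Theorem~\ref{thm:main} goes beyond~\cite{BY} in three ways. The ring is generated by cluster variables, the cluster structure is sink-recurrent, and symmetrizability is not needed.

Our exchange matrices are skew-symmetric if $A$ is symmetric, and skew-symmetrizable if $A$ is symmetrizable. In general they are only sign-skew-symmetric, as in the original definition of Fomin and Zelevinsky~\cite{FZ1}. Such a matrix defines a cluster algebra only if it is \emph{totally mutable}, meaning that it stays sign-skew-symmetric under all sequences of mutations. We therefore need the following result about the usual exchange matrix $B(\beta)$ of a word, recalled in~\eqref{eq:Bbeta}.

\begin{theorem}\label{thm:mutable}
For every generalized Cartan matrix and every braid word $\beta$, the matrix $B(\beta)$ is totally mutable.
\end{theorem}

Every acyclic sign-skew-symmetric matrix has the form $B(\beta)$ (Example~\ref{ex:acyclic}). So Theorem~\ref{thm:mutable} extends the theorem of Huang and Li~\cite{HL} that acyclic matrices are totally mutable. Like them, we unfold to an infinite quiver. In place of their categorical arguments we use a criterion for global foldability in terms of reddening sequences (Proposition~\ref{prop:criterion}).

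The geometric part of the proof combines two known ideas. From~\cite{GLSBS} we take the Deodhar tori of double braid words. From~\cite{Men,CK,BY} we take the passage from $u=\id$ to general $u$ by freezing and deleting variables. They are linked by a rigidity statement: an open torus that differs from a cluster torus by a single divisor is again a cluster torus (Lemma~\ref{lem:rigid}). Because of it, we compute a full exchange matrix only for $u=\id$.

\subsection*{Overview}
Sections~\ref{sec:var} and~\ref{sec:deo} concern braid varieties and their Deodhar tori. Section~\ref{sec:cluster} contains general lemmas on cluster structures. Theorem~\ref{thm:mutable} is proved in Section~\ref{sec:fold} and Theorem~\ref{thm:main} in Section~\ref{sec:proof}. Section~\ref{sec:app} treats braid moves and some consequences.

\section{Kac--Moody braid varieties}\label{sec:var}

\subsection{Notation}
Let $A=(a_{ij})_{i,j\in I}$ be a generalized Cartan matrix, with $a_{ij}=\alpha_j(\alpha_i^\vee)$, Weyl group $W$, and fundamental weights $\omega_i$. Let $G$ be the simply connected minimal Kac--Moody group over $\C$, generated by the images of homomorphisms $\phi_i:\SL_2\to G$. Put
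\[
\sx_i(t)=\phi_i\begin{pmatrix}1&t\\0&1\end{pmatrix},\quad
\sy_i(t)=\phi_i\begin{pmatrix}1&0\\t&1\end{pmatrix},\quad
z_i(t)=\phi_i\begin{pmatrix}t&-1\\1&0\end{pmatrix},\quad \dot s_i=z_i(0).
\]
Thus $z_i(t)=\sx_i(t)\dot s_i$. The lift $\dot w$ of $w\in W$ is defined by any reduced word. Let $H$ be the torus generated by the $\alpha_i^\vee(\Cx)$, and let $B_\pm=HU_\pm$ be the opposite Borel subgroups. We use the following standard facts, none of which requires symmetrizability; see~\cite{KP,Kum,Mar}.
\begin{itemize}
\item $G$ is the disjoint union of the \emph{Birkhoff cells} $\Omega_w=B_-\dot wB_+=U_-H\dot wU_+$.
\item $U_+=\sx_i(\C)\ltimes U^i$, where $U^i$ is normalized by $\phi_i(\SL_2)$. We write $\chi_i:U_+\to\C$ for the projection.
\item If $ws_i>w$, then $\dot w$ conjugates $\sx_i(\C)$ into $U_+$ and $\sy_i(\C)$ into $U_-$. If $ws_i<w$, the roles of $U_\pm$ are exchanged.
\item There is an anti-involution fixing $H$ pointwise and exchanging $\sx_i(t)$ with $\sy_i(-t)$.
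\end{itemize}
The anti-involution fixes each $z_i(t)$ and maps $\Omega_w$ to $\Omega_{w^{-1}}$. Hence each statement about right multiplication below has a mirror version for left multiplication, which we use freely.

Let $\eta_i$ be a highest weight vector of the irreducible module of highest weight $\omega_i$. If $g\in\Omega_w$, then $g\eta_i$ is a nonzero multiple of $\dot w\eta_i$ plus vectors of lower weight, and this property for all $i$ characterizes $\Omega_w$. For $n\in U_+$ we have $n\dot s_i\eta_i=\dot s_i\eta_i+\chi_i(n)\eta_i$.

We call a map from a variety $S$ to $G$ \emph{regular} if it is a finite product of maps $\phi_i\circ f$, with each $f:S\to\SL_2$ a morphism. By integrability, the vectors $g(s)\eta_i$ then lie in a finite-dimensional space, and all matrix coefficients of $g(s)$ are regular functions on $S$.

\subsection{The varieties}
For a word $\beta=i_1\cdots i_m$ in $I$ and $t\in\C^m$, let $g_\beta(t)=z_{i_1}(t_1)\cdots z_{i_m}(t_m)$. For an interval $K\subset[1,m]$, we write $\beta_K$ for the corresponding subword and $g_K$ for the corresponding subproduct.

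\begin{definition}
The \emph{braid variety} is $\R_{u,\beta}=\{t\in\C^m\mid g_\beta(t)\in\Omega_u\}$, with its reduced structure.
\end{definition}

By the description of $\Omega_u$ above, $\R_{u,\beta}$ is closed in a principal open subset of $\C^m$. So it is affine, and its coordinate ring is generated by $t_1,\dots,t_m$ and one unit. The map $t\mapsto(g_{[1,c]}B_+)_{c}$ identifies it with the variety of chains of flags considered in~\cite[Section~2]{GLSBS} and~\cite{BY}. If $\beta$ is a reduced word for $w$, then $t\mapsto g_\beta(t)B_+$ identifies it with the open Richardson variety $(B_-\dot uB_+\cap B_+\dot wB_+)/B_+$.

The semidirect decomposition of $U_+$ gives
\begin{equation}\label{eq:push}
n\,z_i(t)\in z_i(t+\chi_i(n))\,U_+\qquad\text{for } n\in U_+.
\end{equation}

\begin{lemma}\label{lem:step}
Let $w<ws_i$.
\begin{enumerate}
\item If $g\in\Omega_{ws_i}$, then $gz_i(t)\in\Omega_w$ for all $t$.
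\item Let $g\in B_-\dot wn$ with $n\in U_+$, and put $\tau(g)=-\chi_i(n)$. Then $gz_i(t)$ lies in $\Omega_{ws_i}$ if $t=\tau(g)$, and in $\Omega_w$ otherwise. The function $\tau$ is regular along every regular map with values in $\Omega_w$.
\end{enumerate}
\end{lemma}
\begin{proof}
By~\eqref{eq:push}, it is enough to find the cells for $g=\dot w\dot s_i$ and for $g=\dot w$. In the first case $g$ conjugates $\sx_i(t)$ into $U_-$, which gives (1). In the second case use $z_i(0)=\dot s_i$ and $z_i(t)=\sy_i(1/t)\alpha_i^\vee(t)\sx_i(-1/t)$ for $t\neq0$. Finally, for $g\in\Omega_w$ the coefficient of $\dot w\eta_i$ in $gz_i(t)\eta_i$ is $at+b$, where $a\neq0$ and $b$ are matrix coefficients of $g$. It vanishes at $t=\tau(g)$ because $ws_i\omega_i<w\omega_i$. Hence $\tau=-b/a$.
\end{proof}

For $w<ws_i$ we obtain
\begin{equation}\label{eq:rec}
\R_{ws_i,\beta i}\cong\R_{w,\beta},\qquad
\R_{w,\beta i}=(\R_{w,\beta}\times\Cx)\sqcup(\R_{ws_i,\beta}\times\C).
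\end{equation}
The maps to the varieties of $\beta$ forget the last coordinate. The piece $\R_{w,\beta}\times\Cx$ is open, since it is where $g_\beta\eta_i$ has a nonzero component of weight $w\omega_i$.

The next lemma is a simple instance of splicing; compare~\cite{GKSS}.

\begin{lemma}\label{lem:split}
Let $\gamma$ be the word $i$ or $ii$, and let $\delta$ be any word. The open subset of $\R_{u,\gamma\delta}$ on which $g_\gamma\in\Omega_{\id}$ is isomorphic to $\R_{\id,\gamma}\times\R_{u,\delta}$, by a map $(t,t')\mapsto(t,t'')$. For each prefix $\delta'$ of $\delta$, the elements $g_\gamma(t)g_{\delta'}(t')$ and $g_{\delta'}(t'')$ lie in the same Birkhoff cell.
\end{lemma}
\begin{proof}
Write $g_\gamma(t)=\phi_i(M)$. It lies in $\Omega_{\id}$ exactly when $M_{11}\neq0$, and then it lies in $B_-n_0$ for $n_0=\sx_i(M_{12}/M_{11})$. Let $\delta=j_1j_2\cdots$, and define
\[
t''_c=t'_c+\chi_{j_c}(n_{c-1}),\qquad n_c=z_{j_c}(t''_c)^{-1}\,n_{c-1}\,z_{j_c}(t'_c).
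\]
By~\eqref{eq:push}, $n_c$ is a regular map with values in $U_+$, depending only on $t,t'_1,\dots,t'_c$. So $t'\mapsto t''$ is a unitriangular change of coordinates over $\R_{\id,\gamma}$, and $g_\gamma(t)g_{\delta'}(t')\in B_-\,g_{\delta'}(t'')\,U_+$.
\end{proof}

For $s_iu>u$, the mirror version of~\eqref{eq:rec} and Lemma~\ref{lem:split} give
\begin{equation}\label{eq:descend}
\R_{u,\beta}\ \cong\ \R_{s_iu,\,i\beta}\ \supset\ \{t_1\neq0\}\ \cong\ \Cx\times\R_{s_iu,\beta}.
\end{equation}

\begin{proposition}\label{prop:factorial}
The variety $\R_{u,\beta}$ is nonempty if and only if $u\leq\beta$. In that case it is smooth and irreducible of dimension $m-\ell(u)$, and its coordinate ring is factorial.
\end{proposition}
\begin{proof}
The variety $\R_{\id,\beta}$ is a principal open subset of $\C^m$. By~\eqref{eq:descend} and induction, $(\Cx)^{\ell(u)}\times\R_{u,\beta}$ is isomorphic to one as well. This proves the second sentence.

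Let $w<ws_i$. By the mirror version of~\eqref{eq:descend}, if $\R_{ws_i,\beta}$ is nonempty then so is $\R_{w,\beta}$. By~\eqref{eq:rec}, it follows that $\R_{u,\beta i}$ is nonempty exactly when $\R_{\min(u,us_i),\beta}$ is. The relation $u\leq\beta$ obeys the same recursion.
\end{proof}

\section{Deodhar geometry}\label{sec:deo}

Fix $u\leq\beta$. A \emph{chain} is a sequence of intervals $\bK=(\emptyset=K_0\subset K_1\subset\dots\subset K_m=[1,m])$ with $|K_c|=c$. Chains play the role of the double braid words of~\cite{GLSBS}, with the two colors corresponding to the two directions in which an interval can grow.

Put $u_m=u$. If $\beta_{K_c}$ is obtained from $\beta_{K_{c-1}}$ by adding a letter $i$ on the right, put $u_{c-1}=\min(u_c,u_cs_i)$. If it is added on the left, put $u_{c-1}=\min(u_c,s_iu_c)$. For $c=1$ either rule may be used.

\begin{definition}
The \emph{Deodhar torus} of $\bK$ is $T_\bK=\{t\mid g_{K_c}(t)\in\Omega_{u_c}\text{ for all }c\}$. The \emph{prefix torus} is the one given by $K_c=[1,c]$; it is the open stratum of~\cite{Deo}.
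\end{definition}

By~\eqref{eq:rec} and descending induction on $c$, we have
\begin{equation}\label{eq:partial}
\{t\mid g_{K_d}(t)\in\Omega_{u_d}\text{ for all }d\geq c\}\ \cong\ \R_{u_c,\beta_{K_c}}\times(\text{a torus}),
\end{equation}
where the left side is a nonempty open subset of $\R_{u,\beta}$ and the first projection restricts $t$ to $K_c$. Taking $c=0$ shows that $T_\bK$ is a dense open torus. In particular, $\Omega_{u_c}$ is the \emph{generic} cell of $g_{K_c}$, so $u_c$ depends only on the interval $K_c$.

\begin{lemma}\label{lem:compat}\
\begin{enumerate}
\item Let $s_iu>u$, and let $T$ be a Deodhar torus of $\R_{u,\beta}$. Under the mirror version of~\eqref{eq:rec}, $T$ is a Deodhar torus of $\R_{s_iu,i\beta}$, and $\Cx\times T$ is one of $\R_{u,i\beta}$.
\item If $u\leq\delta$, then Lemma~\ref{lem:split} identifies the prefix torus of $\R_{u,\gamma\delta}$ with the product of the prefix tori of the two factors.
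\end{enumerate}
\end{lemma}
\begin{proof}
For (1), extend the chain by adding the new letter last. In (2), the open subset of Lemma~\ref{lem:split} is nonempty. So the generic cell of $g_\gamma$ is $\Omega_{\id}$, and this subset contains the prefix torus. The isomorphism matches the conditions that each prefix lie in its generic cell.
\end{proof}

\begin{definition}
Two open tori $T,T'$ in a variety are \emph{adjacent} if both $T\setminus T'$ and $T'\setminus T$ are nonempty irreducible hypersurfaces.
\end{definition}

Adjacency is preserved by open embeddings and by taking the product with a torus.

\begin{proposition}\label{prop:connected}
Any two Deodhar tori of $\R_{u,\beta}$ are joined by a sequence of Deodhar tori in which consecutive terms are adjacent.
\end{proposition}
\begin{proof}
Encode a chain by the word in $\{\text{left},\text{right}\}^{m-1}$ that records how it grows from $K_1$. Changing a single interval flips the first letter or swaps two neighboring letters, and such moves connect all words. So it suffices to show that two chains differing in one interval have equal or adjacent tori $T,T'$.

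By~\eqref{eq:partial}, we may assume that $\beta=i\gamma j$ and that the differing intervals are $[1,m-1]$ for $T$ and $[2,m]$ for $T'$. Let $v=u_{m-2}$, which is the same for both chains. The first chain shows that $s_iv>v$, and the second that $vs_j>v$. Let $T_0\subset\R_{v,\gamma}$ be the Deodhar torus of the common part of the chains, and let $O\subset\R_{u,\beta}$ be its preimage. Write $g_\beta=z_i(p)\,g\,z_j(q)$, so that $g\in\Omega_v$ on $O$. Then $T$ and $T'$ are the subsets of $O$ where $z_i(p)g$ and $gz_j(q)$, respectively, lie in their generic cells.

\textbf{Case 1:} $s_iv\neq vs_j$. By Lemma~\ref{lem:step}, the cell of $z_i(p)g$ on $O$ is indexed by an element of $\{v,s_iv\}\cap\{u,us_j\}$. This set has at most one element, so $T=O$. Likewise $T'=O$.

\textbf{Case 2:} $u=s_iv=vs_j$. Lemma~\ref{lem:step} forces both $z_i(p)g$ and $gz_j(q)$ into $\Omega_v$. Again $T=O=T'$.

\textbf{Case 3:} $s_iv=vs_j$ and $u=v$. Here $v\alpha_j=\alpha_i$ and $\dot v\dot s_j=\dot s_i\dot v$, so $\dot vz_j(q)=z_i(\pm q)\dot v$. Write $g\in U_-h\dot vU_+$. The characters of $h\in H$ are units on $T_0$, since the values $(v\omega_k)(h)$ are matrix coefficients of $g$. Let $\tau,\tau'$ be the functions of Lemma~\ref{lem:step} for $j$ on the right and for $i$ on the left. Put
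\[
\bar p=p-\tau'(g),\qquad \bar q=\pm\alpha_i(h)\,(q-\tau(g)).
\]
By~\eqref{eq:push} and its mirror version, $g_\beta\in B_-\,z_i(\bar p)z_i(\bar q)\,\dot v\,B_+$. The element $z_i(\bar p)z_i(\bar q)$ lies in $B_-\sx_i(\C)$ if $\bar p\bar q\neq1$, and in $B_-\dot s_i\sx_i(\C)$ otherwise. Since $\sx_i(\C)\dot v=\dot v\sx_j(\C)$, we conclude that
\[
O\cong T_0\times\{(\bar p,\bar q)\mid\bar p\bar q\neq1\},\qquad T=\{\bar p\neq0\},\qquad T'=\{\bar q\neq0\}.
\]
These two tori are adjacent.
\end{proof}

\section{Cluster structures on factorial varieties}\label{sec:cluster}

\subsection{Background on cluster algebras}
Write $[a]_+=\max(a,0)$. A square integer matrix is \emph{sign-skew-symmetric} if $b_{jk}$ and $-b_{kj}$ always have the same sign, where the possible signs are $+$, $0$, $-$. The mutation $\mu_k$ negates row and column $k$, and adds $[b_{jk}]_+[b_{kl}]_+-[-b_{jk}]_+[-b_{kl}]_+$ to every other entry $b_{jl}$. Principal submatrices of totally mutable matrices are totally mutable.

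A \emph{seed} $\Sigma=(\mathbf x,\Bt)$ in a field consists of free generators $x_j$ of the field over $\C$, each declared mutable or frozen, and an integer matrix $\Bt=(b_{jk})$. The rows of $\Bt$ are indexed by all variables and its columns by the mutable ones. We require its \emph{principal part} $B$, formed by the mutable rows, to be totally mutable. For mutable $k$, put
\[
P_k=\prod_jx_j^{[b_{jk}]_+}+\prod_jx_j^{[-b_{jk}]_+},\quad x_k'=P_k/x_k,\quad \yh_k=\prod_jx_j^{b_{jk}},\quad L_k=\C[x_j^{\pm1}:j\neq k].
\]
Mutating $\Sigma$ at $k$ replaces $x_k$ by $x_k'$ and $\Bt$ by $\mu_k\Bt$. The \emph{cluster algebra} $\A(\Sigma)$ is generated by the variables of all seeds mutation equivalent to $\Sigma$ and the inverses of the frozen variables. It is contained in the \emph{upper cluster algebra} $\U(\Sigma)$, the intersection of the Laurent polynomial rings of all these seeds~\cite{FZ1}. We write $\Sigma[S]$ for the seed obtained by freezing a set $S$ of mutable indices.

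The seed is \emph{really full rank} if the rows of $\Bt$ span the full lattice over $\Z$. Freezing preserves this property. So does mutation, which multiplies $\Bt$ on both sides by unimodular matrices~\cite[proof of Lemma~3.2]{BFZ}. For a seed of full rank, $\U(\Sigma)$ is already the intersection of the Laurent rings of $\Sigma$ and of its neighbors $\mu_k\Sigma$~\cite[Corollary~1.9]{BFZ}. These results hold for all totally mutable matrices. Comparing powers of $x_k$ shows that
\begin{equation}\label{eq:rankone}
L_k[x_k^{\pm1}]\cap L_k[(x_k')^{\pm1}]=L_k[x_k,x_k']=\bigoplus_{a\geq0}L_kx_k^a\oplus\bigoplus_{a>0}L_k(x_k')^a.
\end{equation}
Hence, in full rank,
\begin{equation}\label{eq:upper}
\U(\Sigma)=\C[\mathbf x^{\pm1}]\cap\bigcap_{k\text{ mutable}}L_k\big[x_k,\,(1+\yh_k)/x_k\big].
\end{equation}

\subsection{Models}
In the rest of this section, $X$ is an irreducible affine variety with factorial coordinate ring.

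\begin{definition}
A \emph{model} of $X$ is a really full rank seed $\Sigma$ in $\C(X)$ such that $\U(\Sigma)=\C[X]$. Its \emph{cluster torus} $T_\Sigma\subset X$ is the locus where no $x_j$ vanishes.
\end{definition}

Mutations of a model are models.

\begin{lemma}\label{lem:model}
Let $\Sigma$ be a model of $X$, and let $k$ be mutable.
\begin{enumerate}
\item $P_k$ is irreducible in $L_k$. The ring $S_k=\C[X][x_j^{-1}:j\neq k]$ equals $L_k[x_k,x_k']$, and $L_k\cap x_kS_k=P_kL_k$.
\item A regular function on $X$ with no zero on $T_\Sigma$ is a scalar times a Laurent monomial in $\mathbf x$ whose mutable exponents are nonnegative. The mutable variables are pairwise non-associate primes.
\item For any set $S$ of mutable indices, $\Sigma[S]$ is a model of $\{x_j\neq0\text{ for all }j\in S\}\subset X$.
\item The torus $T_\Sigma$ determines $B$, up to relabeling and negating connected components.
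\end{enumerate}
\end{lemma}
\begin{proof}
(1) The columns of $\Bt$ are primitive vectors, so $1+\yh_k$ is irreducible. The ring $S_k$ contains $L_k[x_k,x'_k]$ and is contained in the left side of~\eqref{eq:rankone}. The last claim is read off from the right side of~\eqref{eq:rankone}.

(2) Such a function is a unit of $\C[\mathbf x^{\pm1}]$, and~\eqref{eq:rankone} excludes negative powers of $x_k$. In particular, units of $\C[X]$ involve only frozen variables. Applying the first claim to the factors of $x_k$ shows that $x_k$ is irreducible, hence prime.

(3) By~\eqref{eq:upper} and (1), $\U(\Sigma[S])=\C[\mathbf x^{\pm1}]\cap\bigcap_{k\notin S}S_k$, with $k$ running over mutable indices. By unique factorization this is $\C[X][x_j^{-1}:j\in S]$.

(4) The mutable indices correspond to the components of $X\setminus T_\Sigma$. The ring $L_k$ is spanned by the units on $T_\Sigma$ of order zero along the $k$-th component. By (1), $1+\yh_k$ generates the ideal of elements of $L_k$ that vanish on this component. So $\yh_k$ is determined up to inversion. Its orders along the components form the $k$-th column of $B$, which is thus determined up to sign. Sign-skew-symmetry forces these signs to be constant on connected components.
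\end{proof}

\begin{lemma}\label{lem:rigid}
Let $\Sigma$ be a model of $X$. The open tori of $X$ adjacent to $T_\Sigma$ are exactly the tori $T_{\mu_k\Sigma}$.
\end{lemma}
\begin{proof}
The torus $T_{\mu_k\Sigma}$ is adjacent to $T_\Sigma$ because $P_k$ is irreducible. Conversely, let $T'$ be adjacent to $T_\Sigma$. Since $T'$ is affine, its complement in $X$ is a union of prime divisors. By adjacency, their equations are all mutable variables except one, say $x_k$, together with one new prime $y$. Thus $\C[T']=S_k[y^{-1}]$. This ring is spanned by its units, which are scalar multiples of monomials in $y$ and the $x_j$ with $j\neq k$. So it is the Laurent polynomial ring $L_k[y^{\pm1}]$.

The elements $x_k,x'_k$ of this ring have product $P_k\in L_k$. Hence $x_k=ay^n$ and $x_k'=a'y^{-n}$, where $a,a'\in L_k$ and $aa'=P_k$. Since $x_k$ generates $\C(X)$ over the fraction field of $L_k$, we have $n=\pm1$. Since $P_k$ is irreducible, one of $a,a'$ is a unit. If $a$ were a unit, we would have $T'=T_\Sigma$. So $a'$ is a unit and $T'=T_{\mu_k\Sigma}$.
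\end{proof}

\begin{lemma}\label{lem:cancel}
Let $\Sigma$ be a model of $X=\Cx\times X'$ with $T_\Sigma=\Cx\times T'$. Then $X'$ has a model with cluster torus $T'$ and the same principal part.
\end{lemma}
\begin{proof}
Grade $\C[X]$ by the degree in the coordinate $\xi$ of $\Cx$. Each $x_j$ is a unit of $\C[T'][\xi^{\pm1}]$, so it is homogeneous. Therefore the ideal $P_kL_k=L_k\cap x_kS_k$ is homogeneous. So is its generator $P_k$, which means that $\deg\yh_k=0$.

After rescaling, the unit $\xi$ is a Laurent monomial in the frozen variables. Replace the frozen variables by another basis of the group of such monomials, consisting of $\xi$ and elements of degree zero. Replace each mutable $x_j$ by $x_j\xi^{-\deg x_j}$. Finally, change $\Bt$ so that each $\yh_k$ remains the same function. This alters only the frozen rows, by invertible integer row operations. By~\eqref{eq:upper}, the new seed is again a model. Its row indexed by $\xi$ is zero. Delete this row and the variable $\xi$, and take the degree zero part of~\eqref{eq:upper}.
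\end{proof}

\subsection{Sink-recurrence}
An index $s$ is a \emph{sink} of $B$ if $b_{js}\geq0$ for all $j$, and a \emph{source} if $b_{js}\leq0$ for all $j$. Put $N(s)=\{j\mid b_{js}\neq0\}$. We write $B-S$ for $B$ with the indices in $S$ deleted.

Following~\cite[Section~5]{GLSBS}, the \emph{sink-recurrent} matrices form the smallest class of totally mutable matrices with the following properties. It contains the zero matrices. It is closed under mutation. It contains $B$ whenever $B$ has a sink $s$ such that $B-s$ and $B-s-N(s)$ are in the class.

Mutating at a source $s$ turns it into a sink without changing $N(s)$ or $B-s$. So sources may be used in place of sinks, and the class is closed under negating connected components.

A cluster algebra $\A(\Sigma)$ is \emph{locally acyclic}~\cite{Mul} if its spectrum is covered by localizations $\A(\Sigma')[x_j^{-1}:j\in S]=\A(\Sigma'[S])$, where $\Sigma'$ is mutation equivalent to $\Sigma$ and $\Sigma'[S]$ is acyclic. We repeat the argument of~\cite[Proposition~5.5]{GLSBS} in our generality.

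\begin{lemma}\label{lem:la}
Let $\Sigma$ be a model of $X$ with $\A(\Sigma)=\C[X]$. If its principal part is sink-recurrent, then $\A(\Sigma)$ is locally acyclic.
\end{lemma}
\begin{proof}
Consider any model whose principal part is the direct sum of a sink-recurrent matrix $B$ and a zero matrix. We claim that the variety is covered by open sets as in Lemma~\ref{lem:model}(3), taken in mutation equivalent seeds $\Sigma'$, for which $\Sigma'[S]$ has principal part zero. We induct on the size of $B$. If $B\neq0$, mutate so that $B$ has a sink $s$ as in the definition. One monomial of $P_s$ is a unit, and the other is divisible by $x_j$ for each $j\in N(s)$. So the open sets obtained by freezing $s$ and by freezing $N(s)$ cover the variety. Their principal parts are $B-s$ and $B-s-N(s)$, up to zero summands. This proves the claim.

A full rank seed with principal part zero satisfies $\A=\U$~\cite[Corollary~1.19]{BFZ}. By Lemma~\ref{lem:model}(3), the cover therefore has the required form.
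\end{proof}

\section{Braid word matrices are totally mutable}\label{sec:fold}

Let $\beta=i_1\cdots i_m$. For a position $c$, let $c^-$ and $c^+$ be the previous and the next position carrying the letter $i_c$. Put $c^-=0$ or $c^+=\infty$ if there is none. Call $d$ \emph{mutable} if $d^+\neq\infty$. As in~\cite{BFZ}, define $\Bt(\beta)$, for $c\in[1,m]$ and $d$ mutable, by
\begin{equation}\label{eq:Bbeta}
b_{cd}=\begin{cases}
1&\text{if }c=d^-,\\
-1&\text{if }c=d^+,\\
-a_{i_ci_d}&\text{if }d<c<d^+<c^+,\\
a_{i_ci_d}&\text{if }c<d<c^+<d^+,\\
0&\text{otherwise.}
\end{cases}
\end{equation}
Let $B(\beta)$ be its principal part.

\begin{example}\label{ex:acyclic}
Let $I=[1,n]$ and $\beta=12\cdots n\,12\cdots n$. For $c<d\leq n$ we get $b_{cd}=a_{cd}$ and $b_{dc}=-a_{dc}$. As $A$ varies, this gives every acyclic sign-skew-symmetric matrix, up to relabeling. The matrix is skew-symmetrizable only if $A$ is symmetrizable.
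\end{example}

\subsection{Folding}
We identify a locally finite quiver $Q$ with its skew-symmetric matrix $(b_{pq})$. Let a group $\Gamma$ act on $Q$. The \emph{folded matrix} $Q^\Gamma$ is indexed by orbits and has entries $b_{XY}=\sum_{p\in X}b_{pq}$, for any $q\in Y$. If $Q$ is finite, then $|Y|b_{XY}=-|X|b_{YX}$, so $Q^\Gamma$ is skew-symmetrizable.

Call $Q$ \emph{admissible at} an orbit $Z$ if, for each orbit $X$, the entries $b_{pz}$ with $p\in X$ and $z\in Z$ are all nonnegative or all nonpositive. Taking $X=Z$ shows that there are then no arrows inside $Z$. So the mutations at the vertices of $Z$ commute, and their product $\mu_ZQ$ is a locally finite quiver on which $\Gamma$ acts. It is still admissible at $Z$. For $p,q\notin Z$ its entries are
\begin{equation}\label{eq:orbit}
b_{pq}+\sum_{z\in Z}\big([b_{pz}]_+[b_{zq}]_+-[-b_{pz}]_+[-b_{zq}]_+\big).
\end{equation}
Summing over $p\in X$ gives
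\begin{equation}\label{eq:commute}
(\mu_ZQ)^\Gamma=\mu_Z(Q^\Gamma).
\end{equation}
We call $\mu_Z$ an \emph{admissible orbit mutation}. The quiver is \emph{admissible} if it is admissible at every orbit. It is \emph{globally foldable} if it is admissible and remains so under all sequences of orbit mutations; cf.~\cite[Section~4.4]{FWZ}. Global foldability passes to $\Gamma$-invariant full subquivers.

\subsection{A criterion for global foldability}
In this subsection all matrices are finite and skew-symmetrizable. We use principal coefficients, in the conventions of~\cite{FZ4}. Thus the $C$-matrix $(c_{jk})$ is the bottom half of the matrix obtained by mutating $\binom{B}{\mathrm{Id}}$. The $F$-polynomials start at $1$ and obey
\begin{equation}\label{eq:F}
F_kF_k'=\prod_jy_j^{[c_{jk}]_+}F_j^{[b_{jk}]_+}+\prod_jy_j^{[-c_{jk}]_+}F_j^{[-b_{jk}]_+}.
\end{equation}
A mutation sequence is \emph{reddening} if its final $C$-matrix has no positive entry. We need three known facts.
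\begin{enumerate}
\item[(F1)] The entries of each column of a $C$-matrix weakly share a sign, and each $F$-polynomial has constant term $1$~\cite{GHKK}. If $-C$ is a permutation matrix, then the $g$-vectors are the columns of $C$~\cite{NZ}.
\item[(F2)] Let a cluster variable have $g$-vector $(g_j)$ and $F$-polynomial $F$. Let $\bar F$ be its $F$-polynomial after the initial seed is mutated at $k$. Then
\[
(1+y_k)^{-[-g_k]_+}F(y)=(1+\bar y_k)^{-[g_k]_+}\bar F(\bar y),
\]
where $\bar y_k=y_k^{-1}$ and $\bar y_j=y_jy_k^{[b_{kj}]_+}(1+y_k)^{-b_{kj}}$ for $j\neq k$. See~\cite[Section~6]{FZ4} and~\cite{FG}.
\item[(F3)] Let $(k_1,\dots,k_r)$ be reddening for a quiver $Q$. Then there is an isomorphism $\sigma$ from $Q$ to the final quiver such that column $\sigma(p)$ of the final $C$-matrix is $-e_p$~\cite{BDP}. For every vertex $k$, the sequence $(k,k_1,\dots,k_r,\sigma(k))$ is reddening for $\mu_kQ$, with the same $\sigma$~\cite{Mul2,BHIT}.
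\end{enumerate}

\begin{lemma}\label{lem:quadratic}
A cluster variable with $g$-vector $-e_i$ has $F$-polynomial
\[
F=1+y_i+\sum_k[-b_{ki}]_+\,y_iy_k+(\text{terms of degree at least }3).
\]
\end{lemma}
\begin{proof}
By (F2), $F(y)=(1+y_k)^{\delta_{ik}}\bar F(\bar y)$ for each $k$. Set all variables except $y_k$ to zero. The right side becomes $(1+y_k)^{\delta_{ik}}\rho(1/y_k)$ for a polynomial $\rho$ with $\rho(0)=1$. The left side has no pole at $y_k=0$, so $\rho=1$. Thus every term of $F$ other than $1+y_i$ involves at least two variables.

Now let $k\neq i$ and $j\neq k$. Let $y_jf(y_k)$ be the sum of the terms of $F$ of the form $y_jy_k^a$. Then $f(0)=\delta_{ij}$, and
\[
f(y_k)=y_k^{[b_{kj}]_+}(1+y_k)^{-b_{kj}}\rho(1/y_k)
\]
for some polynomial $\rho$. If $b_{kj}\geq0$, then $f$ is bounded at infinity, hence constant. If $b_{kj}<0$, then $\rho$ is constant because $f$ has no pole at zero. In both cases $f=\delta_{ij}(1+y_k)^{[-b_{kj}]_+}$. Every product of two distinct variables has a factor $y_k$ with $k\neq i$, so this determines all quadratic terms.
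\end{proof}

\begin{proposition}\label{prop:criterion}
Let $\Gamma$ act on a finite quiver $Q$. If $Q$ has a reddening sequence made of admissible orbit mutations, then $Q$ is globally foldable.
\end{proposition}
\begin{proof}
Let $(Z_1,\dots,Z_r)$ be the sequence. By equivariance, its permutation $\sigma$ commutes with $\Gamma$.

We first show that $Q$ is admissible. Apply the same sequence to $Q^\Gamma$. By (F1) and equivariance, the entries $c_{pz}$, with $z$ in a fixed orbit, weakly share a sign at every stage. So~\eqref{eq:commute} extends to $C$-matrices. By~\eqref{eq:F} and induction, the $F$-polynomial of $Q^\Gamma$ at an orbit is obtained from the $F$-polynomial of $Q$ at any vertex of that orbit by setting $y_p=y_{\Gamma p}$ for all $p$.

Let $p$ lie in the orbit $X$. At the end of the sequence, the variable of $Q$ at $\sigma(p)$ has $g$-vector $-e_p$, and the variable of $Q^\Gamma$ at $\sigma(X)$ has $g$-vector $-e_X$. Apply Lemma~\ref{lem:quadratic} to both and compare the coefficients of $y_Xy_Y$. We get
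\[
\sum_{q\in Y}[-b_{qp}]_+=\Big[-\sum_{q\in Y}b_{qp}\Big]_+ .
\]
This is impossible if the numbers $b_{qp}$, $q\in Y$, take both signs. By equivariance, their common sign does not depend on $p\in X$. So $Q$ is admissible.

It remains to show that every $\mu_ZQ$ satisfies the hypothesis again. By (F3), applied once for each vertex of $Z$, the sequence $(Z,Z_1,\dots,Z_r,\sigma(Z))$ is reddening for $\mu_ZQ$. Its first step is admissible because $\mu_ZQ$ is admissible at $Z$. Its last step is admissible because it is applied to a quiver equivariantly isomorphic to $Q$.
\end{proof}

\subsection{Quivers of colored graphs}
Let $D$ be a locally finite simple graph whose vertices are colored by $I$, with adjacent vertices colored differently. Define a quiver $Q(D,\beta)$ on the pairs $(c,v)$, where $c$ is a mutable position and $v\in D$ has color $i_c$. Its entry at $((c,v),(d,w))$ is given by~\eqref{eq:Bbeta} with two changes. The values $\pm1$ become $\pm\delta_{vw}$, and $-a_{i_ci_d}$ becomes the number of edges between $v$ and $w$. This quiver is admissible for every group of color-preserving automorphisms of $D$.

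\begin{lemma}\label{lem:finite}
If $D$ is finite, then $Q(D,\beta)$ is globally foldable for every group $\Gamma$ of color-preserving automorphisms.
\end{lemma}
\begin{proof}
Lift $\beta$ to a word $\tilde\beta$ in the vertices of $D$, replacing each letter $i$ by a block listing all vertices of color $i$. Then $Q(D,\beta)=B(\tilde\beta)$, for the symmetric Cartan matrix of $D$.

We recall the following from~\cite[Section~3 and Theorem~4.1]{SW}. Every word in the letters $\pm v$, $v\in D$, has a quiver. Its vertices $[v,r]$ are the gaps between the $r$-th and $(r+1)$-st occurrences of $\pm v$. For $\tilde\beta$ it is $B(\tilde\beta)$, up to reversing all arrows, which does not affect global foldability. Moreover:
\begin{enumerate}
\item[(a)] The arrows between $[v,r]$ and $[w,r']$ depend only on $r$, $r'$, the pattern of the subword in the letters $\pm v,\pm w$, and whether $v$ and $w$ are adjacent. There are none if $v,w$ are distinct and nonadjacent.
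\item[(b)] The quiver is unchanged if we negate the first letter, or swap neighboring letters $-v,w$ with $v\neq w$. Swapping neighboring letters $-v,v$ mutates at the gap between them.
\item[(c)] Start from a positive word. Repeatedly negate the first letter and move it to the right past all positive letters, until all letters are negative. The resulting mutations form a maximal green sequence, and in particular a reddening sequence.
\end{enumerate}

Consider the part of this sequence coming from the block of a position $c$, and let $n$ be the number of occurrences of $i_c$ after $c$. For each $v$ of color $i_c$ in turn, it mutates at $[v,1],\dots,[v,n]$. By (a), neighboring letters belonging to distinct vertices of the same color can be swapped freely. So we may negate the whole block first and then advance its letters independently. Hence every interleaving of these lists of mutations passes only through quivers of signed words. In such quivers, $[v,r]$ and $[w,r']$ are nonadjacent for distinct $v,w$ of the same color. The corresponding mutations therefore commute, and all interleavings have the same effect, including on the $C$-matrix.

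Choose the interleaving that proceeds in rounds, where round $r$ mutates at $[v,r]$ for all $v$ of color $i_c$. At the start of each round, the quiver is that of the blockwise lift of a word in $\pm I$. By (a), it is $\Gamma$-invariant and admissible. A round is a union of $\Gamma$-orbits with no arrows among them, so mutating at one of these orbits does not change the arrows at the others. Thus the whole sequence consists of admissible orbit mutations, and Proposition~\ref{prop:criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mutable}]
We may assume that $A$ is indecomposable. Let $\TT$ be the colored tree in which each vertex of color $j$ has exactly $-a_{ij}$ neighbors of color $i$ for $i\neq j$, and none of color $j$. It can be built outward from a root, because $a_{ij}=0$ exactly when $a_{ji}=0$. Building isomorphisms outward in the same way shows that its group $\Gamma_0$ of color-preserving automorphisms is transitive on each color. Hence $Q_0=Q(\TT,\beta)$ satisfies $Q_0^{\Gamma_0}=B(\beta)$.

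An admissible quiver folds to a sign-skew-symmetric matrix. By~\eqref{eq:commute}, it therefore suffices to show that $Q_0$ is globally foldable. Suppose not. Then there are quivers $Q_0,\dots,Q_r$, each an admissible orbit mutation of the previous one, such that $Q_r$ is not admissible. So there are vertices $p,q$ and an element $h\in\Gamma_0$ such that $Q_r$ has arrows $p\to q\to hp$, or such that $q=hp$ and $Q_r$ has an arrow $p\to q$.

Let $\Gamma=\langle h\rangle$. Put $S_r=\Gamma p\cup\Gamma q$, and let $S_{k-1}$ consist of $S_k$ and its neighbors in $Q_{k-1}$. By local finiteness, each $S_k$ is a finite union of $\Gamma$-orbits. Let $Q'_k$ be the restriction of $Q_k$ to $S_k$. Let $D\subset\TT$ be the subgraph induced on the vertices that occur in $S_0$. Then:
\begin{enumerate}
\item[(i)] $Q'_0$ is a $\Gamma$-invariant full subquiver of $Q(D,\beta)$;
\item[(ii)] by~\eqref{eq:orbit}, $Q'_k$ is obtained from $Q'_{k-1}$ by mutating at finitely many $\Gamma$-orbits with no arrows among them, and then passing to a $\Gamma$-invariant full subquiver;
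\item[(iii)] $Q'_r$ is not admissible for $\Gamma$.
\end{enumerate}
If some nonzero power of $h$ fixes a vertex of $\TT$, then all $\Gamma$-orbits are finite, because $\TT$ is connected and locally finite. Then $D$ is finite, and (i)--(iii) contradict Lemma~\ref{lem:finite}.

Otherwise $\Gamma\cong\Z$ acts freely. The graph $D$ and the quivers $Q'_k$ are locally finite and have finitely many orbits. So for large $N$, no nontrivial element of $\langle h^N\rangle$ moves a vertex of any of them to within distance two of itself. Then $D/\langle h^N\rangle$ is a finite simple colored graph. Each $Q'_k$ is admissible for $\langle h^N\rangle$ and folds to a finite quiver, with no cancellation of arrows. By~\eqref{eq:commute}, these finite quivers satisfy (i)--(iii) for the graph $D/\langle h^N\rangle$ and the group $\Z/N\Z$. This again contradicts Lemma~\ref{lem:finite}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

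\subsection{The identity element}
Let $\Delta_i(g)$ be the coefficient of $\eta_i$ in $g\eta_i$. Put $x_c=\Delta_{i_c}(g_{[1,c]})$ and $x_0=1$. Since $z_i(t)$ fixes $\eta_j$ for $j\neq i$, we have $\Delta_j(g_{[1,c]})=x_d$, where $d\leq c$ is the last position of the letter $j$, or $d=0$ if there is none. Thus $\R_{\id,\beta}\subset\C^m$ is the locus where the frozen $x_c$ are nonzero, and its prefix torus is the locus where all $x_c$ are nonzero. The next statement is known for symmetrizable $A$~\cite{SW}. We give a proof that works for all $A$.

\begin{proposition}\label{prop:base}
The pair $((x_c)_{c\in[1,m]},\Bt(\beta))$ is a model of $\R_{\id,\beta}$.
\end{proposition}
\begin{proof}
The principal part is totally mutable by Theorem~\ref{thm:mutable}. The last nonzero entry of column $d$ is $-1$, in row $d^+$. Hence $\Bt(\beta)$ is really full rank.

Fix a position $e$, and let $i=i_e$ and $d=e^-$. Let $M_c$ be the $2\times2$ matrix of coefficients of $g_{[1,c]}$ with respect to $\eta_i$ and $\dot s_i\eta_i$. As in~\cite[Theorem~1.17]{FZd},
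\begin{equation}\label{eq:det}
\det M_c=D_c,\qquad\text{where } D_c=\prod_{j\neq i}\Delta_j(g_{[1,c]})^{-a_{ji}}.
\end{equation}
Indeed, as functions of the group element, both sides are invariant under $U_-$ on the left and $U_+$ on the right, and both restrict to the character $2\omega_i-\alpha_i$ of $H$. So they agree on the dense set where $g_{[1,c]}\in\Omega_{\id}$.

If $i_c=i$, then $M_c=M_{c-1}\left(\begin{smallmatrix}t_c&-1\\1&0\end{smallmatrix}\right)$. Otherwise $M_c$ and $M_{c-1}$ have the same first column. Therefore
\begin{equation}\label{eq:linear}
x_e=x_dt_e+f_e,
\end{equation}
where $f_e\in\C[t_1,\dots,t_{e-1}]$ is the upper right entry of $M_{e-1}$. In particular, $x_1,\dots,x_m$ freely generate $\C(t_1,\dots,t_m)$.

Suppose that $d>0$. Solving~\eqref{eq:linear} for $t_1,\dots,t_{e-1}$ in turn never requires division by $x_d$. So
\[
\Lambda:=\C[t_1,\dots,t_{e-1}][x_c^{-1}:c<e,\ c\neq d]=\C[x_c^{\pm1}:c<e,\ c\neq d][x_d].
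\]
For some polynomial $q$ we have
\[
M_d=\begin{pmatrix}x_d&-x_{d^-}\\ q&*\end{pmatrix},\qquad M_{e-1}=\begin{pmatrix}x_d&f_e\\ q&*\end{pmatrix}.
\]
Modulo $x_d\Lambda$, equation~\eqref{eq:det} gives $qx_{d^-}\equiv D_d$ and $-qf_e\equiv D_{e-1}$. Both $D_d$ and $D_{e-1}$ are units of $\Lambda$. Hence
\begin{equation}\label{eq:fe}
f_e\equiv-x_{d^-}D_{e-1}/D_d=-x_e\yh_d\pmod{x_d\Lambda},
\end{equation}
where the equality is the definition~\eqref{eq:Bbeta}. By~\eqref{eq:linear}, it follows that $x_e(1+\yh_d)/x_d\in t_e+\Lambda$. Solving for the $t_c$ with $c>e$ again requires no division by $x_d$. We obtain
\begin{equation}\label{eq:chart}
\C[t_1,\dots,t_m][x_c^{-1}:c\neq d]=L_d[x_d,t_e]=L_d\big[x_d,(1+\yh_d)/x_d\big].
\end{equation}

Each $x_e$ is an irreducible polynomial, by induction on $e$. Indeed, in~\eqref{eq:linear} either $x_d=1$, or $x_d$ is irreducible and does not divide $f_e$, by~\eqref{eq:fe}. The $x_e$ are pairwise non-associate, since $t_e$ is the last coordinate occurring in $x_e$. By unique factorization, the intersection of $\C[\mathbf x^{\pm1}]$ with the rings~\eqref{eq:chart}, over all mutable $d$, is $\C[\R_{\id,\beta}]$. Now apply~\eqref{eq:upper}.
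\end{proof}

\subsection{Construction of the cluster structure}
By Proposition~\ref{prop:factorial}, the results of Section~\ref{sec:cluster} apply to all braid varieties. Call a model of $\R_{u,\beta}$ a \emph{Deodhar model} if its cluster torus is a Deodhar torus. Proposition~\ref{prop:connected} and Lemma~\ref{lem:rigid} give the following.

\begin{corollary}\label{cor:all}
If $\Sigma$ is a Deodhar model of $\R_{u,\beta}$, then every Deodhar torus is the cluster torus of a seed mutation equivalent to $\Sigma$.
\end{corollary}

\begin{proposition}\label{prop:exists}
For all $u\leq\beta$, the variety $\R_{u,\beta}$ has a Deodhar model.
\end{proposition}
\begin{proof}
We induct on the length of the Weyl group element, starting from Proposition~\ref{prop:base}. Suppose that $u<s_iu\leq\beta$ and that $\R_{u,\beta}$ has a Deodhar model. We follow~\eqref{eq:descend} from left to right. By Lemma~\ref{lem:compat}(1), we have a Deodhar model of $\R_{s_iu,i\beta}$. By Corollary~\ref{cor:all}, we may mutate it so that its cluster torus is the prefix torus $T$.

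By Lemma~\ref{lem:compat}(2), $T$ lies in $\{t_1\neq0\}\cong\Cx\times\R_{s_iu,\beta}$ and equals $\Cx\times T'$, where $T'$ is the prefix torus of $\R_{s_iu,\beta}$. By Lemma~\ref{lem:model}(2), $t_1$ is a scalar times a monomial in the cluster. Freeze the mutable variables that divide it. By Lemma~\ref{lem:model}(3), this gives a model of $\{t_1\neq0\}$. Lemma~\ref{lem:cancel} now gives a model of $\R_{s_iu,\beta}$ with cluster torus $T'$.
\end{proof}

The principal part of this model arises from $B(\beta)$ by mutations and deletions of indices. So it is skew-symmetric if $A$ is symmetric, and skew-symmetrizable if $A$ is symmetrizable.

As in~\cite{GLS,CGGLSS}, we get generation by cluster variables by finding each coordinate in a suitable seed.

\begin{proposition}\label{prop:AU}
Every Deodhar model $\Sigma$ of $\R_{u,\beta}$ satisfies $\A(\Sigma)=\U(\Sigma)=\C[\R_{u,\beta}]$.
\end{proposition}
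\begin{proof}
By Lemma~\ref{lem:model}(2), all units of $\C[\R_{u,\beta}]$ lie in $\A(\Sigma)$. So it is enough to show that each $t_c$ does. Choose a chain $\bK$ with $K_1=\{c\}$. On $T_\bK$, the Birkhoff cell of $z_{i_c}(t_c)$ is constant. Thus either $t_c$ vanishes identically, or it has no zero on $T_\bK$. In the second case $t_c\in\A(\Sigma)$, by Corollary~\ref{cor:all} and Lemma~\ref{lem:model}(2).
\end{proof}

\subsection{Sink-recurrence and local acyclicity}
Consider principal parts up to mutation, relabeling, and negation of connected components. By Corollary~\ref{cor:all} and Lemma~\ref{lem:model}(4), all Deodhar models of $\R_{u,\beta}$ give the same class, which we denote by $[u,\beta]$. By Lemma~\ref{lem:compat}(1),
\begin{equation}\label{eq:class}
[s_iu,i\beta]=[u,\beta]\qquad\text{if }s_iu>u.
\end{equation}
In~\cite{GLSBS}, a sink is produced by rotating the word until it begins with $ii$, which uses the longest element. We create the repeated letter with~\eqref{eq:class} instead.

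\begin{proposition}\label{prop:sink}
For all $u\leq\beta$, the class $[u,\beta]$ is sink-recurrent.
\end{proposition}
\begin{proof}
We induct on the length of $\beta$; the empty word is trivial. Write $\beta=i\gamma$ and $v=s_iu$. If $v<u$, then $[u,\beta]=[v,\gamma]$ by~\eqref{eq:class}. If $v>u$ and $v\not\leq\gamma$, then $\R_{u,\beta}\cong\Cx\times\R_{u,\gamma}$ by~\eqref{eq:rec}, and $[u,\beta]=[u,\gamma]$ by Lemmas~\ref{lem:compat}(1) and~\ref{lem:cancel}. In both cases we are done.

Now let $u<v\leq\gamma$. Then $[u,\beta]=[v,ii\gamma]$. Take a model of $X=\R_{v,ii\gamma}$ whose cluster torus is the prefix torus $T$, and let $B$ be its principal part. Put $f=t_1t_2-1$. By Lemmas~\ref{lem:split} and~\ref{lem:compat}(2),
\begin{equation}\label{eq:two}
\{f\neq0\}\cong\{(t_1,t_2)\mid t_1t_2\neq1\}\times\R_{v,\gamma},\qquad T\cong(\Cx)^2\times T'.
\end{equation}
Here $T'$ is the prefix torus of $\R_{v,\gamma}$, and $t_1,f$ are the coordinates on $(\Cx)^2$.

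The zero locus of $t_1$ lies in $\{f\neq0\}$, so~\eqref{eq:two} shows that $t_1$ is prime in $\C[X]$. By Lemma~\ref{lem:model}(2), it is a unit times a mutable variable $x_s$. The function $f$ is a unit on $T$ and equals $-1$ where $x_s=0$, so $f\in L_s$. Since $1+f=t_1t_2$, Lemma~\ref{lem:model}(1) shows that $P_s$ divides $1+f$ in $L_s$. But $1+f$ is irreducible, because $f$ is a coordinate on $T$. Hence $\yh_s=f^{\pm1}$. As $f$ is regular on $X$, the index $s$ is a sink or a source of $B$, and $N(s)$ indexes the prime factors of $f$.

Freezing $s$ gives a model of $\{t_1\neq0\}\cong\Cx\times\R_{v,i\gamma}$. Freezing $N(s)$ as well gives a model of $\{t_1f\neq0\}\cong(\Cx)^2\times\R_{v,\gamma}$. By Lemmas~\ref{lem:compat}(2) and~\ref{lem:cancel},
\[
B-s\in[v,i\gamma]=[u,\gamma],\qquad B-s-N(s)\in[v,\gamma].
\]
Both classes are sink-recurrent by induction. Hence so is $B$.
\end{proof}

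\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Sigma$ be the Deodhar model of Proposition~\ref{prop:exists}. It is really full rank, and $\A(\Sigma)=\U(\Sigma)=\C[\R_{u,\beta}]$ by Proposition~\ref{prop:AU}. It is sink-recurrent by Proposition~\ref{prop:sink}, and locally acyclic by Lemma~\ref{lem:la}. The statement about Deodhar tori is Corollary~\ref{cor:all}.
\end{proof}

\section{Applications and relations to previous work}\label{sec:app}

\subsection{Open Richardson varieties}
The proof of Theorem~\ref{thm:main} used no braid relations between words. Invariance under them follows from the finite type theory.

\begin{proposition}\label{prop:braid}
If $\beta$ and $\beta'$ differ by a braid relation, then the natural isomorphism $\R_{u,\beta}\cong\R_{u,\beta'}$ identifies the two collections of cluster tori.
\end{proposition}
\begin{proof}
Let the relation occupy an interval $K$. It involves a finite-dimensional subgroup of rank two, and the isomorphism changes only the coordinates in $K$, keeping $g_K$ fixed. Choose a chain that runs through the prefixes of $K$ and has $K_c=K$. By~\eqref{eq:partial}, its Deodhar tori for $\beta$ and $\beta'$ are the products of a fixed torus with the two prefix tori of $\R_{u_c,\beta_K}\cong\R_{u_c,\beta'_K}$.

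For a commutation relation these prefix tori coincide. In types $A_2$, $B_2$, and $G_2$, they are cluster tori of mutation equivalent models, by~\cite{GLSB}. By Lemma~\ref{lem:rigid}, they are joined by a sequence of adjacent tori. The same then holds for the two products. Finally, Lemma~\ref{lem:rigid} says that the cluster tori are exactly the tori reachable from a given one by adjacency.
\end{proof}

\begin{corollary}
The coordinate ring of every open Richardson variety in a Kac--Moody flag variety is a locally acyclic, really full rank cluster algebra. Its cluster tori do not depend on the choice of reduced word.
\end{corollary}

\subsection{Curious Lefschetz}
By~\cite[Theorem~10.1]{GLSBS}, which builds on~\cite{LS}, the cluster variety of a sink-recurrent, full rank ice quiver with an even number of vertices has the curious Lefschetz property. Theorem~\ref{thm:main} therefore gives the following.

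\begin{corollary}
If $A$ is symmetric, then every even-dimensional braid variety $\R_{u,\beta}$ has the curious Lefschetz property.
\end{corollary}

For symmetrizable $A$, Theorem~\ref{thm:main} also places $\R_{u,\beta}$ among the full rank sink-recurrent cluster varieties, for which Hu and Shende~\cite{HS} prove homological mirror symmetry.

\subsection{Remaining questions}
The seeds of Bao and Ye~\cite{BY} are defined by an explicit mutation algorithm, while ours are specified by their tori. We have not compared the two. We also leave open the question, raised in~\cite{GLSBS}, of whether the exchange matrices have the Louise property of~\cite{LS}.

\begin{thebibliography}{GLSBS22}

\bibitem[BDP14]{BDP} T.~Br\"ustle, G.~Dupont, and M.~P\'erotin. On maximal green sequences. \emph{Int. Math. Res. Not. IMRN}, 2014.

\bibitem[BFZ05]{BFZ} A.~Berenstein, S.~Fomin, and A.~Zelevinsky. Cluster algebras III: Upper bounds and double Bruhat cells. \emph{Duke Math. J.}, 126, 2005.

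\bibitem[BGL26]{BGL} G.~T. Barkley, C.~Gaetz, and T.~Lam. Combinatorial invariance for the coefficient of $q$ in Kazhdan--Lusztig polynomials. arXiv:2601.07793, 2026.

\bibitem[BHIT17]{BHIT} T.~Br\"ustle, S.~Hermes, K.~Igusa, and G.~Todorov. Semi-invariant pictures and two conjectures on maximal green sequences. \emph{J. Algebra}, 473, 2017.

\bibitem[Bi26]{Bi} Y.~Bi. Monoidal categories associated with Kac--Moody open Richardson varieties in symmetric type. arXiv:2606.05184, 2026.

\bibitem[BY25]{BY} H.~Bao and J.~Y. Ye. Upper cluster structure on Kac--Moody Richardson varieties. arXiv:2506.10382, 2025.

\bibitem[CGG$^+$25]{CGGLSS} R.~Casals, E.~Gorsky, M.~Gorsky, I.~Le, L.~Shen, and J.~Simental. Cluster structures on braid varieties. \emph{J. Amer. Math. Soc.}, 38, 2025.

\bibitem[CK22]{CK} P.~Cao and B.~Keller. On Leclerc's conjectural cluster structures for open Richardson varieties. arXiv:2207.10184, 2022.

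\bibitem[Deo85]{Deo} V.~V. Deodhar. On some geometric aspects of Bruhat orderings I. \emph{Invent. Math.}, 79, 1985.

\bibitem[FG19]{FG} S.~Fujiwara and Y.~Gyoda. Duality between final-seed and initial-seed mutations in cluster algebras. \emph{SIGMA}, 15, 2019.

\bibitem[FWZ17]{FWZ} S.~Fomin, L.~Williams, and A.~Zelevinsky. Introduction to cluster algebras, Chapters 4--5. arXiv:1707.07190, 2017.

\bibitem[FZ99]{FZd} S.~Fomin and A.~Zelevinsky. Double Bruhat cells and total positivity. \emph{J. Amer. Math. Soc.}, 12, 1999.

\bibitem[FZ02]{FZ1} S.~Fomin and A.~Zelevinsky. Cluster algebras I: Foundations. \emph{J. Amer. Math. Soc.}, 15, 2002.

\bibitem[FZ07]{FZ4} S.~Fomin and A.~Zelevinsky. Cluster algebras IV: Coefficients. \emph{Compos. Math.}, 143, 2007.

\bibitem[GHKK18]{GHKK} M.~Gross, P.~Hacking, S.~Keel, and M.~Kontsevich. Canonical bases for cluster algebras. \emph{J. Amer. Math. Soc.}, 31, 2018.

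\bibitem[GKSS25]{GKSS} E.~Gorsky, S.~Kim, T.~Scroggin, and J.~Simental. Splicing braid varieties. arXiv:2505.08211, 2025.

\bibitem[GLS11]{GLS} C.~Geiss, B.~Leclerc, and J.~Schr\"oer. Kac--Moody groups and cluster algebras. \emph{Adv. Math.}, 228, 2011.

\bibitem[GLSB26]{GLSB} P.~Galashin, T.~Lam, and M.~Sherman-Bennett. Braid variety cluster structures, II: general type. \emph{Invent. Math.}, 2026. arXiv:2301.07268.

\bibitem[GLSBS22]{GLSBS} P.~Galashin, T.~Lam, M.~Sherman-Bennett, and D.~Speyer. Braid variety cluster structures, I: 3D plabic graphs. arXiv:2210.04778, 2022.

\bibitem[GY23]{GY} K.~R. Goodearl and M.~T. Yakimov. Cluster algebra structures on Poisson nilpotent algebras. \emph{Mem. Amer. Math. Soc.}, 290, 2023.

\bibitem[HL18]{HL} M.~Huang and F.~Li. Unfolding of acyclic sign-skew-symmetric cluster algebras and applications to positivity and $F$-polynomials. \emph{Adv. Math.}, 340, 2018.

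\bibitem[HS26]{HS} M.~Hu and V.~Shende. Sinks and mirrors. arXiv:2611.11660, 2026.

\bibitem[KP85]{KP} V.~G. Kac and D.~H. Peterson. Defining relations of certain infinite dimensional groups. \emph{Ast\'erisque}, hors s\'erie, 1985.

\bibitem[Kum02]{Kum} S.~Kumar. \emph{Kac--Moody groups, their flag varieties and representation theory}. Birkh\"auser, 2002.

\bibitem[Mar18]{Mar} T.~Marquis. \emph{An introduction to Kac--Moody groups over fields}. European Mathematical Society, 2018.

\bibitem[LS16]{LS} T.~Lam and D.~E. Speyer. Cohomology of cluster varieties I: Locally acyclic case. arXiv:1604.06843, 2016.

\bibitem[M\'en22]{Men} E.~M\'enard. Cluster algebras associated with open Richardson varieties: an algorithm to compute initial seeds. arXiv:2201.10292, 2022.

\bibitem[Mul13]{Mul} G.~Muller. Locally acyclic cluster algebras. \emph{Adv. Math.}, 233, 2013.

\bibitem[Mul16]{Mul2} G.~Muller. The existence of a maximal green sequence is not invariant under quiver mutation. \emph{Electron. J. Combin.}, 23, 2016.

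\bibitem[NZ12]{NZ} T.~Nakanishi and A.~Zelevinsky. On tropical dualities in cluster algebras. \emph{Contemp. Math.}, 565, 2012.

\bibitem[Qin24]{Qin} F.~Qin. Analogs of the dual canonical bases for cluster algebras from Lie theory. arXiv:2407.02480, 2024.

\bibitem[SW21]{SW} L.~Shen and D.~Weng. Cluster structures on double Bott--Samelson cells. \emph{Forum Math. Sigma}, 9, 2021.

\end{thebibliography}

\end{document}
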